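\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\U}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\W}{\mathsf W}
\newcommand{\bK}{\mathbf K}
\newcommand{\bS}{\mathbf S}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dK}{\mathrm d_{\mathrm K}}
\newcommand{\dTV}{\mathrm d_{\mathrm{TV}}}
\newcommand{\law}{\stackrel{\mathrm{law}}{=}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Li}{Li}

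\begin{document}

\title{KPZ on torus: Gaussian fluctuations down to the relaxation scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the KPZ height on a torus of length $L$, for arbitrary initial data, is within Kolmogorov distance $CL^{3/4}t^{-1/2}$ of a Gaussian, and that this bound is optimal. Along the way we prove that the mixing time is of order $L^{3/2}$ and find a formula for all moment Lyapunov exponents.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $L\ge1$ and let $\xi$ be a spacetime white noise on $\R\times\bT_L$, where $\bT_L=\R/L\mathbb Z$. Denote by $\U(t,x;\nu)$ the It\^o solution of the stochastic heat equation (SHE)
\begin{equation}\label{e.she}
\partial_t\U=\tfrac12\Delta\U+\U\xi,
\end{equation}
started from a probability measure $\nu$ on $\bT_L$. Then $\log\U$ is the Cole--Hopf solution of the KPZ equation. Gu and Komorowski \cite[Theorem 1.1]{GK} proved that it satisfies a central limit theorem when the torus is fixed and $t\to\infty$. We determine how large $t$ must be in terms of $L$, and the order of the error.

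Let $B$ be a standard Brownian bridge on $[0,L]$, and put
\[
\gamma_L=\frac1{24}+\frac1{2L},\qquad
\sigma_L^2=\frac{d}{dL}\,\EE\log\int_0^Le^{\sqrt2B(x)}dx .
\]
We write $\dK$ for the Kolmogorov distance. Unless stated otherwise, $c,C>0$ are absolute constants. In particular, they do not depend on $L,t,x,\nu$.

\begin{theorem}\label{t.main}
For all $L\ge1$, $t>0$, $x\in\bT_L$ and all $\nu$,
\[
\dK\Big(\frac{\log\U(t,x;\nu)+\gamma_Lt}{\sigma_L\sqrt t},\,N(0,1)\Big)\le C\,\frac{L^{3/4}}{\sqrt t}.
\]
Moreover, $\sqrt L\,\sigma_L^2\to\sqrt\pi/4$ as $L\to\infty$.
\end{theorem}

No other centering or scaling does better. For a random variable $X$, let $\mathfrak d(X)=\inf_{m\in\R,s>0}\dK(X,N(m,s^2))$.

\begin{theorem}\label{t.sharp}
There are absolute constants $c,L_0,t_0>0$ such that the following hold.
\begin{itemize}
\item[(i)] If $L\ge L_0$ and $t\ge L^{3/2}$, then $\mathfrak d(\log\U(t,x;\nu))\ge cL^{3/4}/\sqrt t$ for all $x,\nu$.
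\item[(ii)] If $t_0\le t\le L^{3/2}$ and $\nu$ is uniform, then $\mathfrak d(\log\U(t,x;\nu))\ge c$.
\end{itemize}
\end{theorem}

Thus, for flat initial data, $t\to\infty$ and any $L=L(t)\ge1$, the height is asymptotically Gaussian \emph{if and only if} $t/L^{3/2}\to\infty$. The mixing time and the Lyapunov exponents are given in Theorems \ref{t.erg} and \ref{t.lyap}. The result of \cite{GK} also covers smooth noise in every dimension. For that case we obtain the rate $t^{-1/2}$ on a fixed torus, see Remark \ref{r.smooth}.

\subsection{Context}
The closest earlier work on a growing torus is by Dunlap, Gu and Komorowski \cite{DGK}. They proved $\sigma_L^2\asymp L^{-1/2}$, using a different expression for $\sigma_L^2$. For stationary initial data they deduced that the variance of the height is of order $tL^{-1/2}$ when $t/L^{3/2}$ is large. They did not obtain a limit law in this regime. Exponential mixing on a fixed torus is proved in \cite{GK,GPgen,Ros}, following earlier work of Sinai \cite{Sin}. The relaxation time $L^{3/2}$ is stated as a heuristic in the survey \cite[Section 2]{GKs}.

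More is known for other models. Gaussian limits in thin domains are proved for first and last passage percolation in \cite{CD,DJP}. The mixing time of TASEP on a ring was found by Schmid and Sly \cite{SS}. At the scale $t\asymp L^{3/2}$, periodic TASEP and ASEP converge to the periodic KPZ fixed point \cite{BLL,ACS}. We do not identify the limit law of \eqref{e.she} at or below that scale.

Brunet and Derrida \cite{BD} predicted the large time cumulants of $\log\U$ by the replica method, see also \cite{BLD}. Their large $L$ limit is the function that Derrida and Lebowitz \cite{DL} found for TASEP. Theorem \ref{t.lyap} proves this limit, including the constant $\sqrt\pi/4$. Non-intersecting Brownian bridges were related to these quantities by Mallick and Prolhac \cite{MP}.

We rely on two substantial published results: the theory of energy solutions of Gubinelli and Perkowski \cite{GP}, and the jointly invariant measures of Corwin, Gu and Sorensen \cite{CGS}. Several ideas are also borrowed. Pairing the solution with an independent bridge comes from \cite{DGK}. Comparison with stationary solutions of different slopes is a standard tool on the line \cite{BQS,BBS}. Rosati \cite{Ros} applied Birkhoff's contraction theorem to the KPZ equation. The last step of our proof is the Nagaev--Guivarc'h spectral method \cite{HH}.

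\subsection{Organization of the paper}
Section \ref{s.ideas} states the two theorems on which the proof rests. They are proved in Sections \ref{s.lyap} and \ref{s.erg}. Section \ref{s.proofs} derives Theorems \ref{t.main} and \ref{t.sharp} from them. The results quoted from the literature are collected in Appendix \ref{s.app}.

\section{Ideas of the proof}\label{s.ideas}

Throughout, $\tau=L^{3/2}$, $\gamma=\gamma_L$, and $\osc f=\sup f-\inf f$.

\subsection{Endpoint distribution of the directed polymer}
Let $\cZ_{t,s}(x,y)$ be the Green's function of \eqref{e.she} and $\cZ_t=\cZ_{t,0}$, so that $\U(t,\cdot\,;\nu)=\cZ_t\nu$. Define
\[
u(t;\nu)=\frac{\U(t,\cdot\,;\nu)}{\int_{\bT_L}\U(t,x;\nu)dx},\qquad
\Delta_t=\sup_{\nu,\nu'}\,\osc\log\frac{\U(t,\cdot\,;\nu)}{\U(t,\cdot\,;\nu')}.
\]
The process $u$ is Markov. Its invariant measure $\pi_\infty$ is the law of $e^B/\int e^B$.

\begin{theorem}\label{t.erg}
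For all $L\ge1$ and $t>0$,
\begin{equation}\label{e.sync}
\EE\min(1,\Delta_t)+\sup_\nu\dTV\big(\mathrm{Law}(u(t;\nu)),\pi_\infty\big)\le Ce^{-ct/L^{3/2}}.
\end{equation}
Conversely, for each $\eps>0$ there is $\delta>0$, independent of $L$, such that $\dTV(\mathrm{Law}(u(t;\delta_0)),\pi_\infty)\ge1-\eps$ for $t\le\delta L^{3/2}$.
\end{theorem}

Tilting the initial data by a slope $\theta$ displaces the polymer by about $\theta t$. Once $\theta t\gg L$, the increments of all periodic solutions are therefore trapped between those of the solutions with slopes $\pm\theta$. Take $\theta=L^{-1/2}$. With probability bounded below, the increments of these two solutions nearly coincide on half of the torus. This gives a Doeblin condition at time $C\tau$ that is uniform in $L$.

\subsection{Moment Lyapunov exponents}
Put $Y_t(\nu)=\log\int_{\bT_L}\U(t,x;\nu)dx+\gamma t$. With independent copies $B_i$ of $B$ and $\lambda\in\R$, define
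\begin{equation}\label{e.kappa}
\begin{aligned}
\kappa_L(\lambda)&=\lim_{n\to\infty}\Big(\EE\prod_{i=1}^n\Big(\int_0^Le^{B_i(x)-B_{i+1}(x)}dx\Big)^\lambda\Big)^{1/n},\\
\Lambda_L(\lambda)&=\int_0^\lambda\partial_L\log\kappa_L(\mu)\,d\mu,\qquad
\Theta_L(a)=L^{3/2}\Lambda_L(a/\sqrt L).
\end{aligned}
\end{equation}

\begin{theorem}\label{t.lyap}
The function $\kappa_L(\lambda)$ is well defined, positive and smooth.

(i) For all $L\ge1$, $t\ge0$, $\lambda\in\R$ and all $\nu$,
\begin{equation}\label{e.mgf}
\big|\log\EE e^{\lambda Y_t(\nu)}-t\Lambda_L(\lambda)\big|\le C(1+\lambda^2L).
\end{equation}

(ii) $\Lambda_L$ is convex, $\Lambda_L''(0)=\sigma_L^2\in[cL^{-1/2},CL^{-1/2}]$, and
\begin{equation}\label{e.Lbound}
0\le\Lambda_L(\lambda)\le C(\lambda^2L^{-1/2}+|\lambda|^3).
\end{equation}

(iii) As $L\to\infty$, $\sqrt L\sigma_L^2\to\sqrt\pi/4$, and $\Theta_L$ converges pointwise on $\R$ to a real analytic function $\Theta$. It satisfies $\Theta(a)\ge a^3/48$ for $a\ge0$, and
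\begin{equation}\label{e.DL}
\Theta\Big(\frac{\Li_{3/2}(w)}{\sqrt{2\pi}}\Big)=\frac{\Li_{3/2}(w)-\Li_{5/2}(w)}{2\sqrt{2\pi}},\qquad w<1,
\end{equation}
where $\Li_s$ is the polylogarithm. In particular, $\Theta'''(0)=4\pi(3^{-3/2}-\frac3{16})>0$.
\end{theorem}

The number $\kappa_L(\lambda)$ is the top eigenvalue of an integral operator on bridges. As with Baxter's $Q$-operator, this operator commutes with the (exponentially tilted) dynamics, so the two share their positive eigenfunction. Both $\Lambda_L'$ and $\partial_L\log\kappa_L$ then turn out to be the same average of the renormalized square of the slope.

\section{A formula for the Lyapunov exponents}\label{s.lyap}

\subsection{A transfer operator}
Let $\W$ be the law of $B-L^{-1}\int B$ on the space of continuous mean zero functions on $\bT_L$, with the supremum norm $\|\cdot\|$. Write $\la F\ra=\int Fd\W$ and $F^*(g)=F(-g)$, and note that $\la F^*\ra=\la F\ra$. By Brownian scaling,
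\begin{equation}\label{e.gauss}
\la e^{|\lambda|\|g\|}\ra\le e^{C(1+\lambda^2L)}.
\end{equation}
Fix $\lambda\in\R$ and define
\[
K(g,f)=\Big(\int_{\bT_L}e^{g-f}\Big)^\lambda,\qquad \bK F(g)=\int K(g,f)F(f)\W(df).
\]
This is a Hilbert--Schmidt operator on $L^2(\W)$ with a positive kernel. By Jentzsch's theorem \cite[Theorem V.6.6]{Sch}, its spectral radius $\kappa>0$ is an algebraically simple eigenvalue, larger in modulus than all the others, with a positive eigenfunction $\psi=\psi_\lambda$. We define $\psi$ everywhere by $\psi=\kappa^{-1}\bK\psi$ and normalize it by $\psi(0)=1$. With $\cD$ the Fr\'echet derivative,
\begin{equation}\label{e.psi}
e^{-|\lambda|\|g\|}\le\psi(g)\le e^{|\lambda|\|g\|},\qquad \|\cD\psi(g)\|\le|\lambda|\psi(g),
\end{equation}
because $\log K$ is $|\lambda|$-Lipschitz in $g$. Since $K(g,f)=K(-f,-g)$, the left eigenfunction is $\psi^*$.

For positive $F\in L^2(\W)$, the ratio $\bK F(g)/(\int e^g)^\lambda$ is bounded above and away from zero. Hence so is $\bK F/\psi$, and
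\begin{equation}\label{e.power}
\la F_1\,\bK^nF_2\ra\asymp\kappa^n\qquad\text{as }n\to\infty
\end{equation}
for positive $F_1,F_2\in L^2(\W)$. The expectation in \eqref{e.kappa} has this form, with $F_1=e^{-\lambda g(0)}$ and $F_2=e^{\lambda g(0)}$. So $\kappa=\kappa_L(\lambda)$.

Now write $g=\sqrt L\,b(\cdot/L)$ and $f=\sqrt L\,b'(\cdot/L)$. The kernel becomes
\begin{equation}\label{e.scaled}
L^\lambda\Big(\int_0^1e^{\sqrt L(b-b')}\Big)^\lambda
\end{equation}
on a space that does not depend on $L$. It is smooth in $(L,\lambda)$ in the Hilbert--Schmidt norm, so $\kappa$ and $\psi$ are smooth as well. Let $\hat\EE$ be the expectation under the probability measure proportional to $\psi^*(g)K(g,f)\psi(f)\W(dg)\W(df)$, and let $\mathsf m(v)=\int ve^v/\int e^v$. First order perturbation theory gives
\begin{equation}\label{e.HF}
\partial_L\log\kappa=\frac\lambda L+\frac\lambda{2L}\hat\EE\,\mathsf m(g-f)
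=\frac\lambda L+\frac1{2L}\frac{\la\cD(\psi\psi^*)(g)[g]\ra}{\la\psi\psi^*\ra}.
\end{equation}
For the second equality, write $\lambda\,\mathsf m(g-f)K=\cD_gK[g]+\cD_fK[f]$ and differentiate the two eigenvalue equations.

\subsection{Commutation with the dynamics}
For the solution $h=\log\U$ with $h_0=g$, let $\bar h_t$ be its spatial mean, $\tilde h_t=h_t-\bar h_t$ and $H_t=\bar h_t+\gamma t$. For $F\ge0$ define
\[
\bS_tF(g)=\EE\big[e^{\lambda H_t}F(\tilde h_t)\big].
\]
If $g\sim\W$, then \eqref{e.rev} and \eqref{e.zero} show that $(\tilde h_0,H_t,\tilde h_t)\law(-\tilde h_t,H_t,-\tilde h_0)$. Therefore
\begin{equation}\label{e.dual}
\la G\,\bS_tF\ra=\la F^*\,\bS_tG^*\ra,\qquad F,G\ge0.
\end{equation}
For a nonzero finite measure $m$ on $\bT_L$, put
\[
\Psi(m)=\int\Big(\int e^{-f}dm\Big)^\lambda\psi(f)\W(df).
\]
By \eqref{e.gauss} and \eqref{e.psi},
\begin{equation}\label{e.Psi}
|\log\Psi(m)-\lambda\log m(\bT_L)|\le C(1+\lambda^2L).
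\end{equation}

\begin{lemma}\label{l.eigen}
There is $\Gamma(\lambda)\in\R$ such that $e^{\lambda\gamma t}\,\EE\Psi(\cZ_tm)=e^{t\Gamma(\lambda)}\Psi(m)$ for all $t$ and $m$. In particular, $\bS_t\psi=e^{t\Gamma(\lambda)}\psi$.
\end{lemma}

\begin{proof}
Let $G(f)=(\int e^fdm)^\lambda$. Transposing $\cZ_t$, which preserves its law, and using \eqref{e.dual}, we get
\begin{equation}\label{e.comm}
\begin{aligned}
e^{\lambda\gamma t}\,\EE\Psi(\cZ_tm)&=\int\psi^*(f)\,e^{\lambda\gamma t}\,\EE\Big(\int\cZ_te^f\,dm\Big)^\lambda\W(df)\\
&=\la\psi^*\,\bS_tG\ra=\la G^*\,\bS_t\psi\ra.
\end{aligned}
\end{equation}
For $m=e^gdx$ this reads $\kappa\bS_t\psi(g)=\bK\bS_t\psi(g)$. By \eqref{e.Psi} and \eqref{e.mom}, $\bS_t\psi(g)\le C_{t,L,\lambda}e^{|\lambda|\|g\|}$, so $\bS_t\psi\in L^2(\W)$. As $\kappa$ is simple, $\bS_t\psi=a_t\psi$ for some $a_t>0$. The right side of \eqref{e.comm} is then $a_t\Psi(m)$. The Markov property gives $a_{t+s}=a_ta_s$, and $a_t$ is locally bounded by \eqref{e.mom}. Hence $a_t$ is an exponential.
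\end{proof}

\begin{lemma}\label{l.der}
We have $\Gamma'(\lambda)=\partial_L\log\kappa_L(\lambda)$. Since $\Gamma(0)=0$, it follows that $\Gamma=\Lambda_L$.
\end{lemma}

\begin{proof}
Let $h_0\sim\W$. Then $H_t$ has all exponential moments, since it differs from $Y_t(dx/L)$ by at most $\|\tilde h_0\|+\|\tilde h_t\|$. By Lemma \ref{l.eigen} and \eqref{e.dual},
\[
\EE\big[\psi_\lambda^*(\tilde h_0)\,(e^{\mu H_1}-e^{\lambda H_1})\,\psi_\mu(\tilde h_1)\big]=(e^{\Gamma(\mu)}-e^{\Gamma(\lambda)})\la\psi^*_\lambda\psi_\mu\ra.
\]
Dividing by $\mu-\lambda$ and letting $\mu\to\lambda$, we find that $\Gamma$ is differentiable and
\[
\Gamma'(\lambda)\,e^{\Gamma(\lambda)}\la\psi\psi^*\ra=\EE\big[\psi^*(\tilde h_0)\,H_1e^{\lambda H_1}\,\psi(\tilde h_1)\big].
\]
We replace the factor $H_1$ by its decomposition \eqref{e.zero}. The variable $\bar w_1$ is $N(0,1/L)$ and independent of $\tilde h$. By Gaussian integration by parts it contributes $\frac\lambda Le^{\Gamma(\lambda)}\la\psi\psi^*\ra$. For the other term, the Markov property at time $s\in[0,1]$, \eqref{e.dual} and Lemma \ref{l.eigen} give
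\[
\EE\big[\psi^*(\tilde h_0)\,Q_\eps(\tilde h_s)\,e^{\lambda H_1}\psi(\tilde h_1)\big]
=\la\psi^*\,\bS_s(Q_\eps\,\bS_{1-s}\psi)\ra=e^{\Gamma(\lambda)}\la Q_\eps\psi\psi^*\ra.
\]
Under $\W$, the real Fourier coefficients $\eta_k$ of $\partial_xg$ are independent standard Gaussians, and $Q_\eps=\sum_k\hat p_\eps(k)^2(\eta_k^2-1)$. Since $\la(\eta_k^2-1)F\ra=\la\eta_k\partial_{\eta_k}F\ra$,
\[
\la Q_\eps\psi\psi^*\ra=\la\cD(\psi\psi^*)(g)[p_{2\eps}\star g]\ra\longrightarrow\la\cD(\psi\psi^*)(g)[g]\ra\qquad\text{as }\eps\to0,
\]
by \eqref{e.psi} and dominated convergence. Thus $\Gamma'(\lambda)$ equals the right side of \eqref{e.HF}.
\end{proof}

\subsection{Proof of Theorem \ref{t.lyap}}
Part (i) follows from the two lemmas and \eqref{e.Psi}. It implies that $\Lambda_L$ is convex. By \eqref{e.HF}, $\Lambda_L'(0)=0$, so $\Lambda_L\ge0$.

Put $a=\lambda\sqrt L$ and $N=\|g\|+\|f\|$. The density defining $\hat\EE$ is proportional to a function that lies between $e^{-2|\lambda|N}$ and $e^{2|\lambda|N}$. With $s=(1+|a|)/\sqrt L$, Jensen's inequality and \eqref{e.gauss} yield
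\[
e^{s\hat\EE N}\le\hat\EE e^{sN}\le e^{C(1+|a|)^2}.
\]
Hence $|\hat\EE\,\mathsf m(g-f)|\le\hat\EE N\le C\sqrt L(1+|a|)$, and \eqref{e.Lbound} follows from \eqref{e.HF}.

At $\lambda=0$ we have $\psi=1$, so $\partial_\lambda\log\kappa_L(0)=\EE\log\int_0^Le^{\sqrt2B}$ and $\Lambda_L''(0)=\sigma_L^2$. Let $b_1,b_2,\dots$ be independent standard bridges on $[0,1]$ and $\phi(\beta)=\EE\log\int_0^1e^{\beta\sqrt2b_1}$. Then $\sqrt L\sigma_L^2=L^{-1/2}+\frac12\phi'(\sqrt L)$. The function $\phi'$ increases strictly from $\phi'(0)=0$ to $\sqrt2\,\EE\max b_1=\sqrt\pi/2$. This proves all the claims about $\sigma_L^2$.

Now fix $a$ and let $L\to\infty$. After division by $L^\lambda$, the kernel \eqref{e.scaled} converges in the Hilbert--Schmidt norm to $e^{a\max(b-b')}$. Let $e^{v(a)}$ be the top eigenvalue of this limit. It is simple, so $v$ is real analytic and the eigenfunctions converge. Also $L^{-1/2}\mathsf m(g-f)\to\max(b-b')$, with the bound $\|b\|+\|b'\|$. Hence \eqref{e.HF} gives $\Theta_L'(a)\to\frac a2v'(a)$, locally boundedly, and
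\[
\Theta_L(a)\to\Theta(a):=\frac12\int_0^asv'(s)\,ds.
\]
Put $M_i=\max(b_i-b_{i+1})\ge0$. As in \eqref{e.power}, $\EE e^{a(M_1+\dots+M_n)}\asymp e^{nv(a)}$. In particular $v$ is convex and $v(0)=0$. Use $M_i\ge b_i(\frac12)-b_{i+1}(\frac12)$ for odd $i$, and $M_i\ge0$ for even $i$. This gives $v(a)\ge a^2/8$ for $a\ge0$. Thus $v'(a)\ge a/8$ and $\Theta(a)\ge a^3/48$.

It remains to compute $v$. Let $q$ be the standard Gaussian density, let $0<y<1$, and consider the Fredholm determinant of $I+yq\,\star$ on $L^2(0,\ell)$:
\[
D(\ell)=\sum_{n\ge0}y^n\int_{0<x_1<\dots<x_n<\ell}\det[q(x_i-x_j)]\,dx.
\]
The trace of the $j$-th power of $q\,\star$ on $L^2(0,\ell)$, divided by $\ell$, is at most $(2\pi j)^{-1/2}$ and tends to this value as $\ell\to\infty$. Expanding $\log D$ in traces, we get
\[
\ell^{-1}\log D(\ell)\to p_y:=-\Li_{3/2}(-y)/\sqrt{2\pi}.
\]
By the Karlin--McGregor formula,
\[
\det[q(x_i-x_j)]=(2\pi)^{-n/2}\,\PP[M_i<x_{i+1}-x_i\text{ for all }i<n].
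\]
Integrating over the $n+1$ gaps, we obtain for $p>0$
\[
\int_0^\infty e^{-p\ell}D(\ell)\,d\ell=\sum_{n\ge0}\frac{y^n}{(2\pi)^{n/2}p^{n+1}}\,\EE\prod_{1\le i<n}e^{-pM_i}.
\]
The left side is finite for $p>p_y$ and infinite for $p<p_y$. The right side is finite exactly when $ye^{v(-p)}<\sqrt{2\pi}\,p$. So equality holds at $p=p_y$. With $w=-y$, this says that
\[
v(a)=\log\frac{\Li_{3/2}(w)}{w}\qquad\text{for }a=\frac{\Li_{3/2}(w)}{\sqrt{2\pi}}.
\]
By analyticity this holds for all $w<1$. Integrating $a\,dv=da-a\,dw/w$ gives \eqref{e.DL}. Finally, $v=2^{-3/2}\sqrt{2\pi}\,a+2\pi(3^{-3/2}-\frac3{16})a^2+O(a^3)$, and $\Theta'''(0)=v''(0)$. \qed

\section{Geometric ergodicity at the relaxation scale}\label{s.erg}

\subsection{Comparison with sloped solutions}
Let $\sZ_t(x,y)$, $x,y\in\R$, be the Green's function on the line with the periodically extended noise. Define
\[
G(\eta)=\log\int_\R\sZ_t(0,y)e^{\eta y}dy+\gamma t-\tfrac12\eta^2t.
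\]
By \eqref{e.shear} and transposition, $G(\eta)\law Y_t(\delta_0)$ for each $\eta$. So \eqref{e.mgf} and \eqref{e.Lbound} imply that, for $T\ge1$, $t\le T\tau$ and $0<a\le1$,
\begin{equation}\label{e.tail}
\PP\big[|G(\eta)|>y\sqrt L\big]\le Ce^{CTa^2-ay}.
\end{equation}
We say that a nonzero Radon measure $m$ on $\R$ has \emph{slope} $\eta$ if $m(A+L)=e^{\eta L}m(A)$ for all $A$. Measures on $\bT_L$ are those of slope $0$. Put
\[
h^m(x)=\log\int_\R\sZ_t(x,y)m(dy),\qquad \mu^m_x(dy)=e^{-h^m(x)}\sZ_t(x,y)m(dy).
\]

\begin{lemma}\label{l.sand}
Let $r,T\ge1$ with $rT\ge36$, and let $\theta=r/\sqrt L$ and $t=T\tau$. There is an event $\mathcal G$ with $\PP[\mathcal G^c]\le Ce^{-cr^2T}$ on which, for all $m_-,\nu,m_+$ of slopes $-\theta,0,\theta$ and all $0\le x\le x'\le L$,
\[
h^{m_-}(x')-h^{m_-}(x)-\log4\le h^\nu(x')-h^\nu(x)\le h^{m_+}(x')-h^{m_+}(x)+\log4.
\]
\end{lemma}

\begin{proof}
We first show that if $m,m'$ have the same slope $\eta$ and $x,x'\in[0,L]$, then
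\begin{equation}\label{e.order}
\mu_x^m\big((z+3L,\infty)\big)\le\mu_{x'}^{m'}\big((z,\infty)\big),\qquad z\in\R.
\end{equation}
Write a sample of $\mu^m_x$ as $y+nL$ with $y\in[0,L)$ and $n\in\mathbb Z$. Given $y$, the law of $n$ is
\[
\pi_{x,y}(n)\propto e^{\eta nL}\sZ_t(x,y+nL)=e^{\eta nL}\sZ_t(x-nL,y),
\]
whatever $m$ is. By \eqref{e.TP}, $\pi_{x,y}$ is increasing in $x$ and decreasing in $y$ in the likelihood ratio order, hence also stochastically. It therefore lies between $\pi_{0,L}$ and $\pi_{L,0}$, which are the shifts of $\pi_{0,0}$ by $-1$ and $+1$. So, with $n_0\sim\pi_{0,0}$, every $\mu_x^m$ lies stochastically between $(n_0-1)L$ and $(n_0+2)L$. This proves \eqref{e.order}.

Let $\mathcal G$ be the event that $|G(\eta)|\le\theta^2t/32$ for $\eta\in\{0,\pm\theta/2,\pm\theta\}$. Since $\theta^2t=r^2T\sqrt L$, the bound on $\PP[\mathcal G^c]$ follows from \eqref{e.tail} with a small absolute constant $a$. Put $z=\theta t/2$. We use \eqref{e.order} to compare with the measures $dy$ and $e^{\theta y}dy$ at the point $0$, and apply Chernoff's bound with parameter $\theta/2$:
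\begin{align*}
\mu^\nu_{x'}\big((z,\infty)\big)&\le\exp\big\{-\tfrac18\theta^2t+\tfrac32\theta L+G(\theta/2)-G(0)\big\},\\
\mu^{m_+}_x\big((-\infty,z)\big)&\le\exp\big\{-\tfrac18\theta^2t+\tfrac32\theta L+G(\theta/2)-G(\theta)\big\}.
\end{align*}
We have $\theta^2t\ge36\,\theta L$ and $\theta L\ge1$. So on $\mathcal G$ both bounds are at most $e^{-3/4}<\frac12$. Integrating \eqref{e.TP} against $\nu(dy)m_+(dy')$ over $y\le z\le y'$, we obtain
\[
e^{h^\nu(x)+h^{m_+}(x')}\ge\tfrac14e^{h^\nu(x')+h^{m_+}(x)}.
\]
This is the upper bound. The lower bound is proved in the same way, with the pair $(m_-,\nu)$ and the threshold $-z$.
\end{proof}

Define
\[
O_t=\sup_\nu\,\osc\log\U(t,\cdot\,;\nu),\qquad R_t=\sup_{x,y}|\log\cZ_t(x,y)+\gamma t|,
\]
and note that
\begin{equation}\label{e.point}
|\log\U(t,x;\nu)+\gamma t-Y_t(\nu)|\le O_t+\log L.
\end{equation}

\begin{corollary}\label{c.osc}
For $t\ge\tau$ and $a\ge0$ we have $\EE e^{aO_t/\sqrt L}\le e^{C(1+a^2)}$. For $\tau\le t\le2\tau$ we have $\EE e^{R_t/\sqrt L}\le C$.
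\end{corollary}

\begin{proof}
Since $\U(t)=\cZ_{t,t-\tau}\U(t-\tau)$, it is enough to bound $O_\tau$. Apply Lemma \ref{l.sand} with $T=1$, $r\ge36$ and $m_\pm=e^{B(y)\pm\theta y}dy$, where $B$ is periodically extended and independent of $\xi$. By stationarity, $h^{m_\pm}-h^{m_\pm}(0)$ is again a bridge of slope $\pm\theta$. Hence $\PP[O_\tau>3r\sqrt L]\le Ce^{-cr^2}$, which gives the first claim. Let $O_t'\law O_t$ be the same quantity for the transposed kernel. Then $R_t\le|Y_t(\delta_0)|+O_t+O_t'+\log L$. The second claim follows from \eqref{e.mgf}, \eqref{e.Lbound} and H\"older's inequality.
\end{proof}

\subsection{A Doeblin condition}

\begin{proposition}\label{p.doeblin}
There are absolute constants $T,p>0$ such that, for all $L\ge1$, $\PP[\Delta_{2T\tau}\le\log576]\ge p$.
\end{proposition}

\begin{proof}
Take $\theta=L^{-1/2}$ and $t=T\tau$. Let $m_\pm$ be the jointly stationary initial data from \eqref{e.joint}. Write
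\[
f=h^{m_-}-h^{m_-}(0),\qquad J=h^{m_+}-h^{m_+}(0)-f.
\]
The pair $(f,f+J)$ has the law \eqref{e.joint}. In particular, $J$ increases from $0$ to $2\sqrt L$ on $[0,L]$. With $I=[0,L/2]$ and $I'=[L/8,3L/8]$, consider the events
\begin{align*}
\mathcal E_1&=\big\{\osc_{[0,L]}f\le2\sqrt L,\ J(L/2)\le\log2\big\},\\
\mathcal E_2&=\big\{\textstyle\min_{I'}f\ge\max_{[L/2,L]}f+10\sqrt L\big\}.
\end{align*}
By Brownian scaling, $\PP[\mathcal E_2]$ is a positive constant independent of $L$. In the representation \eqref{e.joint}, the event $\mathcal E_1$ occurs if
\[
\|B_1\|<\tfrac12\sqrt L,\qquad B_2<\sqrt L\text{ on }I,\qquad B_2>5\sqrt L\text{ on }[5L/8,7L/8].
\]
Indeed, in that case $\int_Ie^{f_2-f_1}/\int_0^Le^{f_2-f_1}\le2e^{-3\sqrt L}\le e^{-2\sqrt L}$. So there is an absolute $p_0>0$ with $\PP[\mathcal E_i]\ge2p_0$ for $i=1,2$. Fix $T\ge36$ so large that $\PP[\mathcal G^c]\le p_0$ in Lemma \ref{l.sand} with $r=1$.

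On $\mathcal G$, for every $\nu$ and $0\le z\le z'\le L$,
\[
-\log4\le(h^\nu-f)(z')-(h^\nu-f)(z)\le J(z')-J(z)+\log4.
\]
Taking $\nu=\delta_y$, we see that on $\mathcal G\cap\mathcal E_1$ the kernel $\cZ=\cZ_t$ satisfies
\begin{equation}\tag{A}
\osc_{z\in\bT_L}\log\cZ(z,y)\le6\sqrt L,\qquad\osc_{z\in I}\log\frac{\cZ(z,y)}{\cZ(z,y')}\le\log64
\end{equation}
for all $y,y'$. On $\mathcal G\cap\mathcal E_2$ it satisfies
\begin{equation}\tag{B}
\cZ(z',y)\le e^{-6\sqrt L}\cZ(z,y)\qquad\text{for all }y,\ z\in I',\ z'\in[L/2,L].
\end{equation}
Both are properties of the kernel alone, and each has probability at least $p_0$. So, with probability at least $p_0^2$, $\cZ_{t,0}$ satisfies (A) and the transpose of $\cZ_{2t,t}$ satisfies (B).

On this event, fix $x,y$. The function $z\mapsto\cZ_{2t,t}(x,z)\cZ_{t,0}(z,y)$ is everywhere on $[L/2,L]$ at most its minimum over $I'$. Denoting its integral over $I$ by $F(x,y)$, we get $F\le\cZ_{2t}\le3F$. The ratio $F(x,y)/F(x,y')$ is an average over $z\in I$ of $\cZ_t(z,y)/\cZ_t(z,y')$. Therefore (A) gives
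\[
\frac{\cZ_{2t}(x,y)\cZ_{2t}(x',y')}{\cZ_{2t}(x,y')\cZ_{2t}(x',y)}\le9\cdot64=576.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t.erg}}
Divide $[0,t]$ into $\lfloor t/(2T\tau)\rfloor$ blocks of length $2T\tau$ and a remainder. Let $N$ be the number of blocks whose kernel has projective diameter at most $\log576$. By \eqref{e.birk}, each such block contracts by $\tanh(\frac14\log576)=\frac{23}{25}$, and no block expands. Hence $\min(1,\Delta_t)\le7(\frac{23}{25})^{N-1}$. The blocks are independent, so Proposition \ref{p.doeblin} gives the bound on the first term in \eqref{e.sync}.

For the second term we use coupling by change of measure, cf.\ \cite{ATW}. Let $f_1,f_2$ be positive continuous densities with $\osc\log(f_1/f_2)\le\delta\le1$, and let $\U_i=\U(\cdot\,;f_i)$. Then $e^{-\delta}\le\U_1/\U_2\le e^\delta$ at all times. For $s\le\tau$, the field $\U=(1-s/\tau)\U_1+(s/\tau)\U_2$ solves \eqref{e.she} with $\xi$ replaced by $\xi+v$, where
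\[
v=\frac{\U_2-\U_1}{\tau\,\U}\quad\text{is adapted and}\quad|v|\le\frac{2\delta}\tau.
\]
By Girsanov's theorem, $\xi+v$ is a white noise under a measure $\mathbf Q$. The entropy of $\PP$ relative to $\mathbf Q$ is at most $2\delta^2L/\tau\le2\delta^2$. Under $\mathbf Q$, the field $\U(\tau)=\U_2(\tau)$ has the law that $\U_1(\tau)$ has under $\PP$. By Pinsker's inequality, the laws of $u(\tau;f_1)$ and $u(\tau;f_2)$ are thus within total variation distance $\delta$. Apply this at time $t-\tau$ to the processes started from $\nu$ and from $\pi_\infty$. The distance at time $t>\tau$ is at most $\EE\min(1,\Delta_{t-\tau})$, which proves \eqref{e.sync}.

For the converse, let $\eps<\frac12$, let $A$ be the arc $[-\eps L,\eps L]$, and let $\eta=\eps L/t$. By transposition and Chernoff's bound, the mass of $u(t;\delta_0)$ outside $A$ is stochastically dominated by
\[
\sum_\pm\exp\Big\{-\frac{\eps^2L^2}{2t}+G(\pm\eta)-G(0)\Big\}.
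\]
If $t\le\delta\tau$, then $L^2/t\ge\sqrt L/\delta$. By \eqref{e.tail}, for $\delta=\delta(\eps)$ small this sum is at most $\frac12$ with probability at least $1-\eps$. On the other hand, $\pi_\infty$ is rotation invariant, so $\pi_\infty[\int_Au\ge\frac12]\le4\eps$. The distance is therefore at least $1-5\eps$. \qed

\section{Proofs of Theorem \ref{t.main} and Theorem \ref{t.sharp}}\label{s.proofs}

\subsection{The moment generating function in a complex disc}
Put
\[
V=L^{-1/2}(\log\U(t,x;\nu)+\gamma t).
\]

\begin{proposition}\label{p.disc}
There is an absolute $c_0>0$ such that $\Theta_L$ extends analytically to the disc $|a|\le c_0$ and, for all $t\ge\tau$ and all $x,\nu$,
\[
\EE e^{aV}=\exp\Big\{\frac t\tau\Theta_L(a)+r(a)\Big\},\qquad|a|\le c_0.
\]
Here $r$ is analytic, $r(0)=0$, and $|\Theta_L|+|r|\le C$ on the disc.
\end{proposition}

\begin{proof}
Let $\mathscr B$ be the Banach space of bounded Borel functions of probability measures on $\bT_L$ that are Lipschitz for the projective distance $\mathrm d$ of Appendix \ref{s.app}. Its norm is $\|F\|=\sup|F|+\mathrm{Lip}(F)$. Define
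\[
P_aF(\nu)=\EE\big[e^{aY_\tau(\nu)/\sqrt L}F(u(\tau;\nu))\big],\qquad\Pi F=\int Fd\pi_\infty.
\]
The invariance of $\pi_\infty$ and \eqref{e.birk} give
\[
\sup|P_0^nF-\Pi F|+\mathrm{Lip}(P_0^nF)\le3\|F\|\,\EE\min(1,\Delta_{n\tau}).
\]
By \eqref{e.sync}, $\|P_0^n-\Pi\|\le Cq^n$ for an absolute $q<1$. Put $q_1=(1+2q)/3$ and $q_2=(1-q)/3$. The resolvent $(w-P_0)^{-1}$ is then bounded by an absolute constant on the set $\{|w|\ge q_1,\ |w-1|\ge q_2\}$.

The maps $\nu\mapsto Y_\tau(\nu)$ and $\nu\mapsto u(\tau;\nu)$ are $1$-Lipschitz for $\mathrm d$. Also $|Y_\tau(\nu)|\le\sqrt L\,R$, where $R=(R_\tau+\log L)/\sqrt L$. Hence the coefficient of $a^k/k!$ in $P_a$ has norm at most $\EE[R^k+kR^{k-1}]$. By Corollary \ref{c.osc}, $P_a$ is analytic and $\|P_a-P_0\|\le C|a|$ for $|a|\le\frac12$. In the same way, for $s\in[\tau,2\tau)$, the function
\[
F_a(\nu)=\EE\exp\big\{aL^{-1/2}(\log\U(s,x;\nu)+\gamma s)\big\}
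\]
is analytic with values in $\mathscr B$, and $\|F_a\|\le C$.

For $|a|\le c$, the Neumann series bounds the resolvent of $P_a$ on the same set. The Riesz projection $\Pi_a$ associated with the circle $|w-1|=q_2$ is analytic and within $C|a|$ of $\Pi$, so it has rank one. Its eigenvalue $\varrho(a)$ is analytic and satisfies $|\varrho(a)-1|<q_2$. Integration over the circle $|w|=q_1$ gives
\[
\|P_a^n-\varrho(a)^n\Pi_a\|\le Cq_1^n.
\]
Note that $|\varrho(a)|>q_1$. For small real $a$ we have $P_a^n1(\nu)=\EE e^{aY_{n\tau}(\nu)/\sqrt L}$, so \eqref{e.mgf} shows that $\log\varrho=\Theta_L$.

Finally, write $t=n\tau+s$ with $s\in[\tau,2\tau)$. The Markov property gives $\EE e^{aV}=P_a^nF_a(\nu)$. The function $\varrho(a)^{-n}P_a^nF_a(\nu)$ is analytic, bounded by $C$, and equal to $1$ at $a=0$. By the Schwarz lemma it is within $\frac12$ of $1$ on a smaller disc of absolute radius. Taking its logarithm completes the proof.
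\end{proof}

\subsection{Proof of Theorem \ref{t.main}}
The limit of $\sqrt L\sigma_L^2$ is part of Theorem \ref{t.lyap}. For the main bound we may assume that $\eps:=\sqrt{\tau/t}\le1$. Put $s^2=\Theta_L''(0)=\sqrt L\sigma_L^2\in[c,C]$. The normalized height is $X=\eps V/s$. Recall that $\Theta_L(0)=\Theta_L'(0)=0$. Proposition \ref{p.disc} and Cauchy's estimates give, for real $|k|\le c/\eps$,
\begin{equation}\label{e.char}
\EE e^{ikX}=\exp\Big\{-\frac{k^2}2+ikm-\frac{ik^3}6\varkappa+O\big(\eps^2(k^2+k^4)\big)\Big\},
\end{equation}
where $m=\eps r'(0)/s$ and $\varkappa=\eps\Theta_L'''(0)/s^3$ are real and $O(\eps)$. Hence, for $|k|\le c_1/\eps$ with a small absolute $c_1$,
\[
|\EE e^{ikX}-e^{-k^2/2}|\le C\eps(|k|+|k|^3)e^{-k^2/4}.
\]
Esseen's inequality \cite[Section XVI.3]{Fel} now yields
\[
\dK(X,N(0,1))\le C\int_{|k|\le c_1/\eps}\frac{|\EE e^{ikX}-e^{-k^2/2}|}{|k|}\,dk+C\eps\le C\eps.\qquad\qed
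\]

\begin{remark}[Smooth noise]\label{r.smooth}
Consider the setting of \cite[Theorem 1.1]{GK}, with a smooth covariance on the unit torus in any dimension, and take $L=\tau=1$. By \cite[Lemmas 4.1 and B.7]{GK}, $e^{R_t}$ has all moments, uniformly in $t\in[1,2]$. Since $\Delta_1\le4R_1<\infty$, \eqref{e.birk} gives $\EE\min(1,\Delta_t)\le Ce^{-ct}$. The proof of Proposition \ref{p.disc} therefore applies, with $\log\varrho$ in place of $\Theta_L$. The central limit theorem of \cite{GK} identifies the first two derivatives of $\log\varrho$ at zero as $0$ and $\sigma^2>0$. The argument above then shows that this theorem holds with error $C/\sqrt t$, where $C$ depends only on the covariance and the dimension.
\end{remark}

\subsection{Proof of Theorem \ref{t.sharp}}
We treat three ranges of $t$. The last two rely on the following observation.

\begin{lemma}\label{l.nongauss}
Suppose that $\limsup_n\EE e^{aV_n}<\infty$ for every $a\in\R$, and that $\liminf_n\log\EE e^{aV_n}\ge ca^3-C(1+a^2)$ for every $a>0$. Then $\liminf_n\mathfrak d(V_n)>0$.
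\end{lemma}

\begin{proof}
Otherwise a subsequence converges in law to a weak limit of Gaussians, which is a possibly degenerate Gaussian. By uniform integrability, $\log\EE e^{aV_n}$ converges along it to a polynomial of degree at most two. This contradicts the cubic lower bound.
\end{proof}

\emph{The range $t\gg\tau$.} By Proposition \ref{p.disc} and Vitali's theorem, $\Theta_L'''(0)\to\Theta'''(0)>0$. So $\varkappa\ge c\eps$ in \eqref{e.char} when $L$ is large. Let $N'\sim N(m',s'^2)$ and $\delta=\dK(X,N')$. We may assume $\delta\le\eps$. By Theorem \ref{t.main}, $|m'|+|s'-1|\le C\eps$ when $\eps$ is small. Then, for $|k|\le1$,
\[
\EE\sin kX-\EE\sin kN'=e^{-k^2/2}\big(k(m-m')-\tfrac16k^3\varkappa\big)+O(\eps^2).
\]
Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi(k)ke^{-k^2/2}dk=0$ and $\int\chi(k)k^3e^{-k^2/2}dk=6$. The function $\varphi(x)=\int\chi(k)\sin(kx)dk$ is of Schwartz class, and
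\[
c\eps-C\eps^2\le|\EE\varphi(X)-\EE\varphi(N')|\le\|\varphi'\|_{L^1}\,\delta.
\]
This proves (i) for $t\ge C_0\tau$, with an absolute constant $C_0$.

\emph{The range $\tau\le t\le C_0\tau$.} Consider any sequence of $(L,t,x,\nu)$ in this range with $L\to\infty$. By \eqref{e.mgf}, \eqref{e.Lbound}, \eqref{e.point} and Corollary \ref{c.osc}, $\EE e^{aV}$ is bounded for each $a\in\R$. For $a>0$, the Cauchy--Schwarz inequality gives
\begin{align*}
\log\EE e^{aV}&\ge2\log\EE e^{aY_t(\nu)/(2\sqrt L)}-\log\EE e^{a(O_t+\log L)/\sqrt L}\\
&\ge2\Theta_L(a/2)-C(1+a^2).
\end{align*}
By Theorem \ref{t.lyap}(iii), Lemma \ref{l.nongauss} applies. This completes the proof of (i).

\emph{The range $t\le\tau$.} Let $U_L(t)$ be the value at $(t,0)$ of the solution on $\bT_L$ with initial data $1$. By transposition, $\log U_L(t)+\gamma_Lt\law Y_t(\delta_0)$. Consider any sequence with $t\to\infty$ and $L\ge t^{2/3}$, and put
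\[
V'=t^{-1/3}(\log U_L(t)+\gamma_Lt),\qquad\lambda=at^{-1/3}.
\]
For fixed $a$, eventually $|\lambda|<1$. It suffices to check the hypotheses of Lemma \ref{l.nongauss} for $V'$.

Let $0<\lambda<1$. The variable $U_L(t+s)$ is the product of a copy of $U_L(s)$ and an average of the solution at time $t$. The first factor and the averaging weights depend only on the noise after time $t$. By Jensen's inequality, $\EE U_L(t)^\lambda$ is supermultiplicative in $t$. With \eqref{e.mgf} and \eqref{e.Lbound}, this gives
\[
\log\EE e^{aV'}\le t\Lambda_L(\lambda)\le C(a^2+a^3),\qquad a>0.
\]

Next, let $\ell=L/\lceil Lt^{-2/3}\rceil\in[\frac12t^{2/3},t^{2/3}]$. Mollify the noises on $\bT_L$ and $\bT_\ell$ by the same Gaussian kernel and lift them to $\R$. Since $L\mathbb Z\subset\ell\mathbb Z$, the covariance of the second noise dominates that of the first pointwise. Kahane's inequality \cite{Kah} says that the average of $e^{\mathcal X-\EE\mathcal X^2/2}$ over the index of a centered Gaussian field $\mathcal X$ increases in the convex order when the covariance increases pointwise. We apply it to the Feynman--Kac formula and remove the mollification, which preserves the convex order by $L^1$ convergence. We obtain
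\[
\EE U_L(t)^\lambda\le\EE U_\ell(t)^\lambda\quad(\lambda<0),\qquad\EE U_L(t)^\lambda\ge\EE U_\ell(t)^\lambda\quad(0<\lambda<1).
\]
Moreover $0\le(\gamma_\ell-\gamma_L)t\le t^{1/3}$ and $1\le t/\ell^{3/2}\le3$. Now use \eqref{e.mgf} and \eqref{e.Lbound} on $\bT_\ell$. The first inequality shows that $\EE e^{aV'}$ is bounded for each $a<0$. The second gives, for $a>0$,
\[
\log\EE e^{aV'}\ge\Theta_\ell(a/\sqrt2)-C(1+a^2).
\]
Since $\ell\to\infty$, Theorem \ref{t.lyap}(iii) and Lemma \ref{l.nongauss} prove (ii). \qed

\appendix
\section{Results from the literature}\label{s.app}

\subsection{The projective distance}
For nonzero finite measures, let
\[
\mathrm d(\nu,\nu')=\inf\{\log(b/a):a\nu'\le\nu\le b\nu'\}\in[0,\infty].
\]
For positive continuous densities this is $\osc\log(\nu/\nu')$. The projective diameter of a positive continuous kernel $\cZ$ is
\[
\Delta(\cZ)=\sup_{\nu,\nu'}\mathrm d(\cZ\nu,\cZ\nu')=\sup_{x,x',y,y'}\log\frac{\cZ(x,y)\cZ(x',y')}{\cZ(x,y')\cZ(x',y)},
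\]
so that $\Delta_t=\Delta(\cZ_t)$. Birkhoff's theorem \cite{Bir} states that
\begin{equation}\label{e.birk}
\mathrm d(\cZ\nu,\cZ\nu')\le\tanh(\Delta(\cZ)/4)\,\mathrm d(\nu,\nu').
\end{equation}

\subsection{The Green's function}
The kernels $\cZ_{t,s}$ are positive and continuous, and they form a flow with stationary independent increments. For fixed $L,T,p$,
\begin{equation}\label{e.mom}
\sup_{t\le T,\,\nu}\EE e^{p|Y_t(\nu)|}<\infty,
\end{equation}
see \cite[Lemma B.2]{GK}. The kernel $\sZ_t$ is constructed in \cite{CGS}. It satisfies $\sZ_t(x+L,y+L)=\sZ_t(x,y)$ and $\cZ_t(x,y)=\sum_n\sZ_t(x,y+nL)$. The laws of both kernels are invariant under translation and under the transposition $x\leftrightarrow y$. Furthermore,
\begin{gather}
\sZ_t(x,y)\sZ_t(x',y')\ge\sZ_t(x',y)\sZ_t(x,y'),\qquad x\le x',\ y\le y',\label{e.TP}\\
\int_\R\sZ_t(0,y)e^{\eta y}dy\law e^{\eta^2t/2}\int_\R\sZ_t(0,y)dy.\label{e.shear}
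\end{gather}
For mollified noise these standard facts follow from the Feynman--Kac formula. For \eqref{e.TP} one switches two paths at their first crossing. For \eqref{e.shear} one uses the invariance of the law of the noise under $(s,y)\mapsto(s,y+\eta s)$. Both pass to the white noise limit. See \cite{AJRS} for a detailed account on the line.

\subsection{Stationary solutions}
Let $h_0\sim\W$ be independent of $\xi$, and use the notation of Section \ref{s.lyap}. Then $\tilde h$ is stationary, and $\EE\bar h_t=-\gamma_Lt$ with the value of $\gamma_L$ given in the introduction \cite{BGK,GKs}. Up to a deterministic linear drift, $h$ is the unique energy solution of the KPZ equation. See \cite[Theorems 2.4 and 2.10]{GP}, together with Section 2.3 and the appendix there for the torus, and \cite{GJ} for existence. We use two consequences. First, time reversal changes the sign of the nonlinearity, so
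\begin{equation}\label{e.rev}
(\tilde h_s)_{0\le s\le t}\law(-\tilde h_{t-s})_{0\le s\le t}.
\end{equation}
Second, the equation tested against a constant reads
\begin{equation}\label{e.zero}
H_t=\bar w_t+\lim_{\eps\to0}\frac1{2L}\int_0^tQ_\eps(\tilde h_s)\,ds\qquad\text{in }L^2(\PP).
\end{equation}
Here $\bar w_t=L^{-1}\int_0^t\int_{\bT_L}\xi$, $p_\eps$ is the heat kernel on $\bT_L$, and $Q_\eps(g)$ is $\|\partial_xp_\eps\star g\|_{L^2}^2$ minus its $\W$-mean. The process $\bar w$ is independent of $\tilde h$, because $e^{-\bar w_t+t/(2L)}\U$ solves the SHE driven by $\xi-\dot{\bar w}$.

Finally, let $\theta>0$, $f_1(x)=B_1(x)-\theta x$ and $f_2(x)=B_2(x)+\theta x$, with independent bridges $B_1,B_2$. On $[0,L]$ consider the pair
\begin{equation}\label{e.joint}
(f_1,\,f_1+J),\qquad J(x)=\log\Big(1+(e^{2\theta L}-1)\frac{\int_0^xe^{f_2-f_1}}{\int_0^Le^{f_2-f_1}}\Big).
\end{equation}
Extend $e^{f_1}dx$ and $e^{f_1+J}dx$ to measures $m_-$ and $m_+$ on $\R$ of slopes $-\theta$ and $\theta$, independent of $\xi$. The main theorem of \cite{CGS}, for two slopes and after rescaling, states that $(h^{m_-}-h^{m_-}(0),\,h^{m_+}-h^{m_+}(0))$ has the law \eqref{e.joint} at every time $t$. The marginals of this law are bridges of slopes $-\theta$ and $\theta$.

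\end{document}
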